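# The Spatially Homogeneous Wave Kinetic Equation: Finite Time Blow-up without Condensation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the four-wave kinetic equation of the cubic Schrödinger equation in three dimensions. An isotropic solution can blow up only by concentrating at zero wave number, which is how condensation begins. We prove that without isotropy there is a second kind of singularity. There is a nonnegative Schwartz datum whose solution becomes unbounded in finite time, along wave numbers tending to infinity, while it stays bounded in $L^p_{\rm loc}$ for every $p<\infty$ and all its moments stay bounded. The proof rests on the amplification of thin packets placed on a spiral of resonant squares, a trilinear estimate for the waves they generate, and an arithmetic weight which keeps these waves away from the next packets.

**Key words:** wave kinetic equation, anisotropic solutions, finite time blow-up, condensation, resonant rectangles.

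## 1. Introduction

The kinetic equation of weak turbulence for the cubic Schrödinger equation [6] was derived rigorously by Deng and Hani [4], [5]; their derivation is valid as long as the kinetic solution remains smooth. Up to a constant factor the equation is

$$\partial_tf(t,v)=\int_{\mathbb R^6}\big(f_1f_2(f+f_3)-ff_3(f_1+f_2)\big)\,d\mu,\qquad v\in\mathbb R^3,\tag{1.1}$$

where $f_j=f(t,v_j)$ and
$$v_1=v+\alpha,\quad v_2=v+\beta,\quad v_3=v+\alpha+\beta,\qquad d\mu=\delta(\alpha\cdot\beta)\,d\alpha\, d\beta .$$
Thus $v,v_1,v_3,v_2$ are the consecutive vertices of a rectangle. If we put
$$G(g,h,k)=\int g(v_1)h(v_2)k(v_3)\,d\mu,\quad K(g,h)=\int g(v_1)h(v_2)\,d\mu,\quad N(g,h)=\int g(v_1)h(v_3)\,d\mu,$$
then (1.1) reads
$$\partial_tf=\mathcal A[f]f+G(f,f,f),\qquad \mathcal A[f]=K(f,f)-2N(f,f).$$

Local well-posedness was proved by Germain, Ionescu and Tran [11]. Escobedo and Velázquez [9] proved blow-up and condensation in finite time for isotropic solutions. For the related Boltzmann equation for bosons see [10], [13]; for other dispersion laws and kernels see [14], [16]. Numerical work [12], [15] indicates that a singularity close to $|v|^{-2.47}$ forms at the origin. To our knowledge, every singular solution of (1.1) constructed so far is isotropic. For non-radial condensation in three-wave models see [17]. Which solutions become singular, and in what way, is a question raised in [5, Section 1.5.3] and [8].

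For isotropic solutions the place of the singularity is known. Let $I=\int f|v|^{-1}dv$. The integral of a radial $f\ge0$ over any plane is at most $I/2$, and its Newtonian potential is at most $I$. Hence $K(f,f),N(f,f)\le I^2/2$, and $G(f,f,f)\le\|f\|_\infty I^2/2$. So an isotropic solution of finite mass cannot blow up while it is bounded in $L^p$ near the origin for some $p>3/2$. We ask whether, in general, blow-up requires concentration at some finite wave number. The answer is no.

Write $\langle v\rangle=(1+|v|^2)^{1/2}$ and $\|f\|_{L^p_k}=\|\langle v\rangle^kf\|_{L^p}$.

**Definition 1.1.** A solution on $[0,T)$ is a function which is bounded in $L^\infty_4$ on each compact subinterval and satisfies (1.1) in time-integrated form.

Such solutions are unique, and they preserve nonnegativity and the Schwartz class (see Appendix).

**Main Result.**

**Theorem 1.2.** *There is a Schwartz function $f_0\ge0$ on $\mathbb R^3$ whose solution $f$ exists on $[0,1)$ and has the following properties.*

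*(I) There are $t_n\uparrow1$ and $|\zeta_n|\to\infty$ such that*
$$\|f(t_n)\|_{L^p(\{|v-\zeta_n|\le1\})}\to\infty\qquad\forall\,p\in[4/3,\infty].$$

*(II) The function $\sup_{t<1}f(t,\cdot)$ belongs to $L^p_{\rm loc}(\mathbb R^3)$ for every $p<\infty$, and to $L^p_k$ for all $1\le p<4/3$, $k\ge0$. As $t\uparrow1$, $f(t)$ converges in each of these spaces.*

**Remark 1.3.** (1) By (II), neither a Dirac mass nor a power singularity appears at any finite wave number, and no mass or energy is lost. We do not prove local boundedness in $L^\infty$, nor stability of the blow-up.

(2) The mechanism is as follows. Take two packets of length $a$, thickness $c\ll a^2$ and mass $M$, lying along two perpendicular lines. They interact with themselves at a rate about $M^2/a^2$. But near the intersection of the lines they amplify waves at the much larger rate $M^2/(cd)$, where $d$ is their distance from that point. Four such packets amplify four tiny seeds farther from the origin, and these do the same in a shorter time.

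(3) Generations of resonant rectangles were used for the Schrödinger equation on the torus by Colliander, Keel, Staffilani, Takaoka and Tao [2]; see also the infinite cascades of Chen [1]. Blow-up through a sequence of layers, each amplifying the next, is used for fluids by Córdoba and Martínez-Zoroa [3]. We borrow these two general ideas. The main difficulty here is that the packets generate many other waves, which must be shown not to swamp the seeds.

The rest of the paper is organized as follows. In Section 2 we fix the geometry and the time scales. In Section 3 we estimate collision integrals of thin functions. In Section 4 we decompose the solution and bound the generated waves. In Section 5 we construct the solution and finish the proof of Theorem 1.2. Section 6 is an appendix on the local theory.

## 2. Resonant Squares and Time Scales

In this section we choose the positions, sizes and amplitudes of the packets. We write $v=(\xi,z)\in\mathbb C\times\mathbb R$ and identify $\mathbb C$ with the plane $z=0$. Let
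$$\omega=\frac5{3-2i},\qquad D_n=|\omega|^n,\qquad \mathcal S_n=\{i^k\omega^n:\ k=0,1,2,3\}.$$
Note that $|\omega|>1$. Points of $\mathcal S_n$ are called *sites of generation $n$*. For a site $\zeta$, let $e_\zeta$ be the unit vector in the direction $(1+5i)\zeta$.

**Lemma 2.1.** *Let $\zeta\in\mathcal S_n$, $u=\omega\zeta$, $\iota=iu/5$ and $d_n=|\omega-1|D_n$. Let $\zeta'\in\mathcal S_j$, $\zeta'\ne\zeta$.*

*(i) $u-\zeta=d_ne_\zeta$, $u-i\zeta=-\frac32d_ne_{i\zeta}$, $u+\iota=\zeta+i\zeta$, and $e_u\perp u-\iota$. In particular $\zeta,u,i\zeta,\iota$ form a rectangle.*

*(ii) If $j\le n$, then $|(\zeta'-\zeta)\cdot e_\zeta|\ge cD_n$.*

*(iii) If $\zeta'\ne\pm i\zeta$, then $|e_\zeta\cdot e_{\zeta'}|\ge13^{-|n-j|/2}$.*

*(iv) The line $\zeta+\mathbb Re_\zeta$ contains $\omega\zeta$ and $-i\omega\zeta$. Any other $\zeta'$ is at distance at least $e^{-C(n+j)}$ from it.*

**Proof.** Part (i) follows from
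$$\omega-1=\tfrac{2}{13}(1+5i),\qquad \omega-i=-\tfrac{3i}{13}(1+5i),\qquad 1+i-\omega=\tfrac{i\omega}5 .$$
For (iii), note that $\omega$ is parallel to $3+2i$, and that $(3+2i)^m$ has nonzero integer real and imaginary parts for $m\ge1$.

In the frame $(e_\zeta,ie_\zeta)$ the vector $\zeta'-\zeta$ equals $26^{-1/2}D_n\big(x-(1-5i)\big)$, where $x=i^k\omega^{j-n}(1-5i)$. Up to order and signs, the coordinates of $x$ for $j-n=1,0,-1,-2,-3,-4$ are
$$(5,5),\quad(1,5),\quad\tfrac15(7,17),\quad\tfrac1{25}(55,37),\quad\tfrac1{125}(239,1),\quad\tfrac1{625}(719,475).$$
For $j-n\le-5$ we have $|x|<0.995$. For $j-n\ge2$, the prime $3-2i$ divides the denominator of $x$ but not that of $\bar x$. So $\operatorname{Im}x$ is a non-integer with denominator dividing $13^{j-n}$. This gives (ii) and (iv). $\square$

Let $L_{j,l}=\sum_{m=j}^l\mathbb Z[i]\omega^m$ for $0\le j\le l$. Nonzero elements of $L_{j,l}$ have modulus at least $13^{-l/2}$. Valuations at the primes $2+i$, $3-2i$ and $1+i$ give, in this order,
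$$\mathcal S_j\cap L_{j+1,l}=\emptyset,\qquad\mathcal S_{l+1}\cap L_{j,l}=\emptyset,\qquad\text{a sum of an odd number of sites is nonzero.}\tag{2.1}$$

**Lemma 2.2.** *For every $k$ there is $c(k)>0$ such that a nonzero sum of at most $k$ sites of generations $\ge j$ has modulus at least $c(k)D_j$.*

**Proof.** We may take $j=0$ and a sum of modulus at most $1$. Order the generations as $m_1\ge\dots\ge m_k\ge m_{k+1}:=0$. After deleting terms, we may suppose that no initial partial sum vanishes. The $i$-th partial sum has modulus at least $D_{m_i}13^{-(m_1-m_i)/2}$ and at most $(k+1)D_{m_{i+1}}$. By induction on $i$, all the gaps $m_i-m_{i+1}$ are bounded in terms of $k$. So only finitely many sums occur. $\square$

**Sizes.** Let $q$ be a large absolute constant, and put
$$a_n=e^{-qn^2},\qquad\theta_n=e^{-2qn},\qquad b_n=\theta_n^{1/2}a_n,\qquad c_n=\theta_na_n^2 .$$
Then $a_{n+1}=e^{-q}\theta_na_n$. We use only generations $n\ge n_0$, where $n_0$ is chosen large after $q$. The following conventions are used throughout.

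- Constants in $\lesssim$ may depend on $q$ but not on $n_0$.
- $\Pi_n$ denotes a factor $e^{Cn}$ with $C$ absolute, which may change from line to line. We choose $q$ so that all such factors are at most $\theta_n^{-1/100}$.
- Factors $e^{O(n\log n)}$ are written $a_n^{o(1)}$.

**An arithmetic weight.** Fix $0<\delta\le1/100$ and put
$$\kappa=\delta^2/1000,\qquad H=e^{(5-\delta)/\kappa},\qquad\sigma=\kappa qn^2,\qquad\varrho=n^{10}|\omega|^{\delta n}.$$
Call *digits* the point $0$ and the sites of generations in $(\delta n,n]$. A site of generation $>2\delta n$ has cost $1$; every other digit has cost $H$. Define
$$\nu_n(\xi)=\inf\Big\{\sum_{i=1}^k{\rm cost}(\zeta_i)+\varrho^{-1}\Big|\xi-\sum_{i=1}^k\zeta_i\Big|\ :\ k\text{ odd},\ \zeta_i\text{ digits}\Big\}.$$
Let $\bar\nu_n$ be the smaller of $n$ and the infimum of $\nu_n$ over the unit discs centred at the points of $\mathcal S_{n+1}\cup\frac15\mathcal S_{n+1}$. Set
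$$w_n(v)=\min\big\{\max\{\nu_n(\xi),2\},\,\bar\nu_n\big\}^\sigma .$$
Since $\nu_n(\xi_1+\xi_2-\xi_3)\le\sum\nu_n(\xi_i)$, we have
$$w_n(v_1+v_2-v_3)\le3^\sigma\max_iw_n(v_i),\qquad w_n(v)\le e^{\sigma|v-v'|/\varrho}w_n(v').\tag{2.2}$$

**Lemma 2.3.** *We have $\bar\nu_n\to\infty$. For $n$ large, $w_n\ge a_n^{-5+\delta}$ on $\{|\xi|\le\varrho\}$.*

**Proof.** Suppose $\bar\nu_n\le k<n$. Using Lemma 2.1(i), some $u\in\mathcal S_{n+1}$ is within $(k+1)\varrho$ of a sum of at most $k+2$ sites of generations in $(\delta n,n]$. This range contains an interval $(j,j')$ of length at least $n/(2k+6)$ in which none of these generations lies.

By (2.1) and Lemma 2.2, $u$ differs from the sum of the terms above that interval by at least $c(k+3)D_{j'}$. But this difference is $O(kn^{10}D_j)$, which is impossible for large $n$.

If $|\xi|\le\varrho$ and $\nu_n(\xi)<H$, then an odd sum of fewer than $H$ sites of generations $>2\delta n$ has modulus at most $(H+1)\varrho$. This again contradicts (2.1) and Lemma 2.2. Finally, $H^\sigma=a_n^{-5+\delta}$. $\square$

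Unless stated otherwise we take $\delta=1/100$.

**Time scales.** Choose a nondecreasing sequence $\gamma_n\to\infty$ with
$$\gamma_{n+1}\le\min\{2\gamma_n,\ \log n,\ \tfrac\kappa4\log\bar\nu_n\}$$
for large $n$, and put $A_n=\gamma_nqn^2$. For $n\ge n_0$ we have $\gamma_n\ge10$, $n^2\le A_n\le n^3$ and $A_{n+1}\le3A_n$. Starting from $m_{n_0}\equiv1$ and $R_{n_0-1}=1$, define on $[0,1]$
$$R_n=A_{n+1}\Big/\int_0^1m_n^2\,dt,\qquad g_n=R_nm_n^2,\qquad m_{n+1}(t)=\exp\Big(-\int_t^1g_n\Big).$$
Thus $m_{n+1}$ increases from $e^{-A_{n+1}}$ to $1$. Put also $t_n^*=1-\theta_n^2/R_n$ and
$$\varepsilon_{n_0}=n_0^{-10},\qquad\varepsilon_n(t)=\min\{1,R_{n-2}^2(1-t)^2\}+n^{-10}\quad(n>n_0).$$

**Lemma 2.4.** *(i) $R_n/R_{n-1}$ is comparable to $A_{n+1}$, $R_n\le n^{4n}$, and $\int_0^1m_n\lesssim1/R_{n-1}$.*

*(ii) If $l\ge n_0+2$ and $1-t\ge1/R_{l-3}$, then $m_l(t)\le e^{1-A_l}$. This applies when $l>1.01n$ and $t\le t_n^*$.*

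*(iii) $m_l\le eR_n^{1/2}m_n$ for $l\ge n>n_0$.*

*(iv) $\int_t^1g_n\varepsilon_n\lesssim n^{-1}\varepsilon_{n+1}(t)$.*

**Proof.** From $m_n\le1$ we get $m_n(t)\ge e^{-R_{n-1}(1-t)}$. Hence $R_n\le e^2A_{n+1}R_{n-1}$, and for $n>n_0$
$$m_n(t)\le\exp\big(-e^{-2}R_{n-1}\min\{1-t,1/R_{n-2}\}\big).\tag{2.3}$$
If $R_{n-1}\ge A_nR_{n-2}/5$, then (2.3) gives $\int_0^1m_n^2\le5/R_{n-1}$ and $\int_0^1 m_n\lesssim 1/R_{n-1}$. This proves (i) by induction.

If $R_jm_j(t)^2\le1$, then $m_{j+1}(t)\le e^{1-A_{j+1}}$, and so $R_{j+1}m_{j+1}(t)^2\le1$. Together with (2.3) this gives (ii); in the last case of (ii) we use $R_{l-3}/R_n\ge\theta_n^{-2}$. It also gives (iii), which is trivial when $R_nm_n(t)^2>1$.

For (iv) let $y=R_{n-1}(1-t)$. By (2.3), $\int_0^1g_n\varepsilon_n\lesssim A_n^{-1}+n^{-7}$, which suffices when $y\ge1$. For $y\le1$, the bound $g_n\le R_n$ gives
$$\int_t^1g_n\varepsilon_n\lesssim y^3/A_n+A_nn^{-10}y\lesssim y^2/n+n^{-13}.\qquad\square$$

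**Packets.** For $\zeta\in\mathcal S_n$ write $v-\zeta=(x_1e_\zeta+x_2ie_\zeta,z)$, and set
$$|v-\zeta|_\zeta=\max\Big\{\frac{|x_1|}{a_n},\frac{|x_2|}{c_n},\frac{|z|}{b_n}\Big\},\qquad\varphi_\zeta(v)=\varphi\Big(\frac{x_1}{a_n}\Big)\varphi\Big(\frac{x_2}{c_n}\Big)\varphi\Big(\frac z{b_n}\Big).$$
Here $\varphi\in C_c^\infty((-1,1))$ is even, nonincreasing on $[0,1]$, and equal to $1$ on $[0,1/2]$. Define
$$K_n^0=\frac{a_n^2b_n^2c_n}{d_n}\Big(\int\varphi\Big)^4\int\varphi(y)\varphi(3y/2)\,dy,\qquad\Lambda_n=\Big(\frac{R_n}{2K_n^0}\Big)^{1/2},\qquad\lambda_n=\Lambda_nb_nc_n,$$
and $\lambda_n(t)=\lambda_nm_n(t)$. Then $\lambda_n^2$ is a constant multiple of $\theta_nD_nR_n$. So $\lambda_n$ increases with $n$, $\lambda_n=a_n^{o(1)}$ and $\Lambda_n=a_n^{-3+o(1)}$. By Lemma 2.4(i),
$$\int_0^1\lambda_j(t)\lambda_n(t)\,dt\le\Pi_n\theta_n\quad(j\le n),\qquad(1-t_n^*)\lambda_n^2\le\Pi_n\theta_n^3.\tag{2.4}$$

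## 3. Collision Integrals of Thin Functions

In this section we introduce a class of majorants and show that it is stable under $G$. We begin with three elementary facts.

First, each distance $|v-v_i|$ equals the distance between the two other vertices.

Second, for fixed $v$, any two of $v_1,v_2,v_3$ may be used as integration variables. The gradient of $\alpha\cdot\beta$ in one of them, say $y'$, is $\pm(y''-y')$, where $y''$ is the remaining one of the three.

Third, for nonnegative product functions $g_i(\xi)\eta_i(z)$ we have
$$G(g_1\eta_1,g_2\eta_2,g_3\eta_3)\le\big(\eta_1*\eta_2*\eta_3(-\cdot)\big)(z)\,\sup_{x\in\mathbb R}G_x(g_1,g_2,g_3)(\xi).\tag{3.1}$$
Here $G_x$ is the planar operator with measure $\delta(\alpha\cdot\beta-x)d\alpha\,d\beta$. In the same way, $K$ and $N$ are bounded by $\|\eta_1\|_1\|\eta_2\|_1$ times $\sup_xK_x$ and $\sup_xN_x$.

On a line, $\alpha\cdot\beta$ is a polynomial of degree at most two in the moving vertex. Suppose that $h$ is supported in a strip of width $w$ and direction $e$, and that $|e\cdot(y''-y')|\ge d$ for $y'\in\operatorname{supp}h$, $y''\in\operatorname{supp}k$. Then, for any order of the arguments,
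$$G_x(g,h,k)\lesssim d^{-1}\|g\|_1\,w\|h\|_\infty\|k\|_\infty.\tag{3.2}$$

**Atoms.** For $0<r\le1$ let $h(r)=r\exp\big(-\sqrt{q\log(1/r)}\big)$. Then $h(a_n)=b_n$, $h(r)\gtrsim r^{3/2}$, and $h(Sr)\le Se^{\sqrt{q\log S}}h(r)$ for $1\le S\le 1/r$. A *block* of radius $r$ and centre $\xi_0$ is a function
$$\frac1{rh(r)}\,1_{\{|\xi-\xi_0|\le r,\ |z-z_0|\le h(r)\}},\qquad z_0\in\mathbb R\text{ arbitrary}.$$
There are three kinds of *atoms of type $l$*:

- a *tile* $\tau_{\zeta,s}=(b_lc_l)^{-1}1_{\{|v-\zeta|_\zeta\le s\}}$, with $\zeta\in\mathcal S_l$ and dilation $1\le s\le a_l^{-1/4}$;
- a *lattice block*, that is, a block with $\xi_0\in L_{j,l}$ and $r\ge a_j$ for some $j\le l$;
- a *unit block*, that is, $13^{4l}$ times a block of radius $1$ with any centre.

Let $\|M\|_l$ be the infimum of $\sum x_i$ over all bounds $|M|\le\sum x_iM_i$, where $x_i\ge0$ and the $M_i$ are lattice or unit blocks of type $l$.

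Two tiles at sites $\zeta$ and $i\zeta$ are called *crossed*. Below, $S$ denotes the largest dilation among the tiles present, with $S=1$ if there are none. The planar factor of an atom is normalized to have height $1/c_l$ or $1/r$.

**Lemma 3.1.** *Let $g,h$ be tiles or blocks which are not crossed. Then*
$$K(g,h)+N(g,h)\lesssim S^{10}\Pi_k,$$
*where $k$ is the largest generation of a tile ($k=0$ if there is none).*

*For crossed tiles at $\zeta,i\zeta\in\mathcal S_n$ we have $N\lesssim S^{10}\theta_n^{-1/2}$ and $K\lesssim S^{10}\theta_n^{-1}$. If moreover $S=1$, then $K\lesssim\theta_n^{-1/2}$ for $|v-\omega\zeta|\ge C_0a_n$, where $C_0$ is an absolute constant.*

**Proof.** Consider indicators of planar rectangles with long directions $e,e'$, lengths $\ell,\ell'$ and widths $w,w'$. In both $K_x$ and $N_x$, for fixed $\alpha$, the second function is integrated over a line perpendicular to $\alpha$. This integral is
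$$\lesssim\min\{w'/|\alpha\cdot e'|,\ \ell'/|\alpha|\}.\tag{3.3}$$
Use the first bound where $|\alpha\cdot e'|\ge ww'/\ell'$, and the second elsewhere. Integrating in $\alpha$ gives
$$K_x+N_x\lesssim\frac{ww'}{|e\cdot e'|}\log\Big(2+\frac{\ell\ell'}{ww'}\Big).$$
A disc lies in a square of any orientation, so the first claim follows from Lemma 2.1(iii).

Now let the tiles be crossed. We drop the index $n$ and put $u=\omega\zeta$. If $\xi$ is at distance at least $CSa$ from the axis of the first tile, (3.3) gives the planar bound $S^2$. By symmetry, $K_x\lesssim S^2$ unless $|\xi-u|\lesssim Sa$. In that case $|\alpha|\ge1$, and (3.3) gives $K_x\lesssim S^3a^2/c=S^3\theta^{-1}$.

For $N_x$ with $\xi$ near the first axis, fix the opposite vertex in the second tile. The adjacent vertex then runs over a circle whose centre is at distance at least $1$ from the first axis. The arc inside the first tile has angular measure $\lesssim\sqrt{Sc}$. Hence $N_x\lesssim S^3a/\sqrt c=S^3\theta^{-1/2}$.

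Finally let $S=1$, $|\xi-u|\lesssim a$ and $|z|\ge a$. Integrating the delta function in the third coordinate of $v_1$ gives $K\lesssim a^2/(b|z|)\le\theta^{-1/2}$. $\square$

The next lemma describes the amplification.

**Lemma 3.2.** *Let $\zeta\in\mathcal S_n$ and $u=\omega\zeta$.*

*(i) On $\{|v-u|\le2C_0a_n\}$ we have $K(\varphi_\zeta,\varphi_{i\zeta})\le K_n^0(1+CD_n^{-1})$. Within this ball the function is supported in a set $Z_u$ of volume $\lesssim a_n^4$, on which $|v-u|_u\lesssim\theta_n^{-4}$.*

*(ii) On $\operatorname{supp}\varphi_u$ we have $K(\varphi_\zeta,\varphi_{i\zeta})=K_n^0(1+O(D_n^{-1}))$. For bounded $g$, the functions $K(g\varphi_\zeta,\varphi_{i\zeta})$ and $K(\varphi_\zeta,g\varphi_{i\zeta})$ have oscillation $\lesssim K_n^0\|g\|_\infty D_n^{-1}$ there.*

**Proof.** Use coordinates centred at $u$ in which
$$v_1=(-d+s,\,y,\,z),\qquad v_2=(y',\,-\tfrac32d+s',\,z'),\qquad v=(x_1,x_2,x_3).$$
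Then $\alpha\cdot\beta=X-X_1y'-X_2y$, where
$$X_1=d-s+x_1,\qquad X_2=\tfrac32d-s'+x_2,\qquad X=X_1x_1+X_2x_2+(z-x_3)(z'-x_3).$$
Integration in $y'$ replaces $\varphi(y'/c)$ by $X_1^{-1}\varphi\big((X-X_2y)/(X_1c)\big)$.

The convolution of two even unimodal functions is maximal at $0$. This gives the upper bound in (i). If $\alpha\cdot\beta=0$, then $|x_1+\frac32x_2|\lesssim a^2$. By Lemma 2.1(i), this says that the coordinate of $v-u$ along $ie_u$ is $O(a^2)$, which proves the statement on $Z_u$.

On $\operatorname{supp}\varphi_u$ we have $|X|\lesssim dc_{n+1}+a_na_{n+1}+b_n^2\lesssim c_n$. So the factor above equals $d^{-1}\big(\varphi(3y/(2c))+O(D_n^{-1})\big)$. This and its symmetric counterpart give (ii). $\square$

**Proposition 3.3.** *Let $g_1,g_2,g_3$ be atoms which are not three tiles at one site. Let their types, in increasing order, be $l_1\le l_2\le l$. Let $k$ be the largest of $l_2$ and the generations of the tiles. Then*
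$$\|G(g_1,g_2,g_3)\|_l\le S^{50}\Pi_k\,\theta_{l_2}^{-\chi},$$
*where*

- *$\chi=1$ if all three atoms are tiles;*
- *$\chi=4/3$ if $g_1,g_2$ are crossed tiles and $g_3$ is a block;*
- *$\chi=5/6$ otherwise.*

*In the second case, if $S=1$, the part of $G$ outside the ball of Lemma 3.1 satisfies the bound with $\chi=5/6$.*

**Proof.** Let $\rho$ be the largest of the block radii and of the numbers $a_j$ belonging to the tiles. Then $G$ is supported in a cylinder of radius $O(S\rho)$ and height $O(Sh(\rho))$, whose axis passes through $\xi_1+\xi_2-\xi_3$. Here the $\xi_i$ are the centres of the atoms.

If there is no unit block, this point lies in some $L_{j,l}$ with $a_j\le\rho$. If there is one, we cover the cylinder by unit blocks. A factor $13^{4l}$ is then absorbed by the norm, and the factors of the two lower types are absorbed by $\Pi_k$. In both cases, after removing these factors,
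$$\|G\|_l\lesssim S^{10}\rho h(\rho)\sup G.\tag{3.4}$$
When there is a tile, let $j$ be the least generation of a tile, and let $\zeta$ be the site of such a tile.

**Step 1.** Suppose there is no tile, or the largest block radius satisfies $r\ge\theta_j^{1/6}a_j$. We bound the largest block by its supremum and apply Lemma 3.1 to the other two atoms.

If $\rho>r$, then all blocks have type $>j$, so $j=l_1$, and $\rho h(\rho)/(rh(r))\le\Pi_j\theta_j^{-1/3}$. Crossed tiles have generation $l_2$. All the claims now follow from (3.4).

From now on there is a tile, and all blocks have radius less than $\theta_j^{1/6}a_j$. Thus $\rho=a_j$ and $j=l_1$, and a block of type $l'$ has its centre in $L_{j+1,l'}$. By (2.1),
$$\text{the centre of such a block is at distance at least }13^{-l'/2}\text{ from }\zeta.\tag{3.5}$$
By (3.1) and (3.4), it suffices to bound $a_j\sup G_x$.

**Step 2.** Suppose there is a tile at a site other than $\zeta$. Apply (3.2) with this tile as $h$ and the tile at $\zeta$ as $k$. By Lemma 2.1(ii) we may take $d=1$. The planar integral of the third atom is $\lesssim S^2a_j$ for a tile, and $\lesssim\theta_j^{1/6}a_j$ for a block. So $a_jG_x$ is $\lesssim S^3\theta_j^{-1}$ or $\lesssim S\theta_j^{-5/6}$ respectively.

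**Step 3.** Suppose there are two blocks. If $CSa_j\le13^{-l_2/2}$, apply (3.2) with the block of type $l_2$ as $h$, the tile as $k$, and $e$ pointing from that block to $\zeta$. By (3.5), $a_jG_x\lesssim13^{l_2/2}\theta_j^{-5/6}$.

Otherwise we bound the tile by its supremum. This gives $a_jG_x\lesssim a_j/c_j\le a_j^{-2}\lesssim S^213^{l_2}$.

**Step 4.** It remains to treat two tiles at $\zeta$ and one block, of radius $r$, centre $\xi_0$ and type $l$. We drop the index $j$.

Suppose the block is at $v_3$. Since $|v_3-v_1|\le|v_1-v_2|\lesssim Sa$, (3.5) shows that $G=0$ unless $a^{-1}\lesssim S13^{l/2}$. In that case $G\lesssim S(bc)^{-2}\lesssim S^813^{4l}$ on a set of bounded diameter. So $G$ is bounded by $O(S^8)$ unit blocks.

Suppose the block is at $v_2$; the case of $v_1$ is symmetric. Write $\beta=(\beta_1,\beta_2)$ in the frame of the tiles. Then $|\beta_1|\le2Sa$ and $|\beta_2|\le2Sc$. Integrating first over the line on which $v_1$ lies, we get
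$$G_x(\xi)\lesssim\frac1{rc^2}\int_{|\xi+\beta-\xi_0|\le r,\ |\beta_2|\le2Sc}\min\Big\{\frac{Sc}{|\beta_1|},\frac{Sa}{|\beta_2|}\Big\}\,d\beta .$$

If $|\xi-\xi_0|\ge C(r+Sc)$, then $|\beta_1|\ge|\xi-\xi_0|/2$, and the integral gives $G_x\lesssim S^2/|\xi-\xi_0|$. For all $\xi$, integration in $\beta_1$ and then in $\beta_2$ gives $G_x\lesssim S^2\log(1/c)/\max\{r,c\}$. Hence
$$G_x(\xi)\lesssim\frac{S^3\log(1/c)}{r+c+|\xi-\xi_0|}\,1_{\{|\xi-\xi_0|\lesssim Sa\}}.$$

We split this function into $O(\log(1/c))$ dyadic discs of radii at least $r$, centred at $\xi_0$. The $z$-factor in (3.1) is $\lesssim S/b$ on an interval of length $O(Sb)$, and we cover it by stacking blocks. These are lattice blocks of type $l$. Therefore $\|G\|_l\lesssim S^{50}\log^2(1/c)$. $\square$

## 4. Upper Bounds for the Generated Waves

We look for a solution of the form
$$f=\sum_\zeta F_\zeta+\sum_{l\ge n_0}J_l,\qquad F_\zeta=P_\zeta+U_\zeta,\qquad P_\zeta=\Lambda_nm_n(t)\varphi_\zeta(v)\,e^{E_\zeta(t)+O_\zeta(t,v)}\quad(\zeta\in\mathcal S_n).$$
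Here $P_\zeta$ is the amplified packet, $U_\zeta$ is a correction of similar shape, and $J_l$ collects the other waves which involve generation $l$ and no later one. We call $P_\zeta,U_\zeta,J_l$ the *pieces*, of types $n,n,l$. Put
$$T_\zeta=(b_nc_n)^{-1}(1+|v-\zeta|_\zeta)^{-100},\qquad W_l(v)=|\xi|/D_l+|z| .$$

**Definition 4.1.** Let $\mathcal X$ be the space of families $(E_\zeta,O_\zeta,U_\zeta,J_l)$ of complex Borel functions, continuous in $t\in[0,1]$, with $O_\zeta$ defined for $v\in\operatorname{supp}\varphi_\zeta$. The norm is the infimum of those $X$ for which, for all indices:

- (a) $|E_\zeta(t)|\le X\varepsilon_n(t)$ and $|O_\zeta|\le Xn^{-10}$;
- (b) $|U_\zeta|\le X\theta_n^{1/2}\lambda_n(t)e^{-2|v-\zeta|}T_\zeta$;
- (c) $|J_l|\le X\theta_l^{-1/20}\lambda_l(t)e^{-W_l}M_l(v)$ for some $M_l$ with $\|M_l\|_l\le1$;
- (d) $\int\sup_t|J_l|\,dv\le Xa_l^{9/10}$;
- (e) $\sum_{l\le n}\sup_t|J_l|\le Xa_n^{-5}/w_n$.

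This is a Banach space. In the rest of this section the family has norm at most $1$.

Let $s$ run over the powers of $2$ in $[1,a_n^{-1/4}]$. The part of $T_\zeta$ outside the largest tile has $\|\cdot\|_n$-norm $\lesssim1$. Hence
$$|P_\zeta|\lesssim\lambda_n(t)e^{-W_n}\tau_{\zeta,1},\qquad|U_\zeta|\lesssim\theta_n^{1/2}\lambda_n(t)e^{-W_n}\Big(\sum_ss^{-100}\tau_{\zeta,s}+M\Big),\quad\|M\|_n\le1.\tag{4.1}$$
The weights $s^{-100}$ absorb the powers of $S$ from Section 3. We also have
$$|F_\zeta|\lesssim\Lambda_nm_ne^{-2|v-\zeta|},\qquad\int\sup_t|F_\zeta|\,dv\le a_n^{1-o(1)},\qquad|J_l|\le a_l^{-13/5}m_le^{-W_l}.\tag{4.2}$$

For $\zeta\in\mathcal S_n$ and $u=\omega\zeta$, define
$$\chi_u=1_{\{t\le t_n^*\}}1_{\{|v-u|\le C_0a_n\}},\qquad k_u=2\chi_uK(P_\zeta,P_{i\zeta}),\qquad\rho=\mathcal A[f]-\sum_uk_u .$$
For $u\in\mathcal S_{n_0}$ we set $\chi_u=k_u=0$.

Let $\mathcal G_l$ be the sum of the terms $G(g_1,g_2,g_3)$ over all triples of pieces with largest type $l$, with two modifications. We omit the triples whose three pieces belong to one $F_\zeta$. A term with $\{g_1,g_2\}=\{P_\zeta,P_{i\zeta}\}$ is multiplied by $1-\chi_{\omega\zeta}$.

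Then $f$ solves (1.1) provided
$$\begin{aligned}
\partial_tP_\zeta&=\mathcal A[f]P_\zeta,\\
\partial_tU_u&=k_uU_u+\rho U_u+G(F_u,F_u,F_u)+\Sigma_u,\\
\partial_tJ_l&=\rho J_l+\mathcal G_l,
\end{aligned}\tag{4.3}$$
where $\Sigma_u=k_u(f-F_u)+2\chi_uG(P_\zeta,P_{i\zeta},f)$. Indeed, $k_uP_\zeta=0$ for $\zeta\ne u$.

**Lemma 4.2.** *Sum $K$ and $N$ over the majorants (c), (4.1) of all pairs of pieces with larger type $l$, multiplying $K$ by $1-\chi_{\omega\zeta}$ for the pairs $P_\zeta,P_{i\zeta}$. The result is at most a function $r_l(t)$ with $\int_0^1r_l\le\theta_l^{1/4}$.*

*Consequently $|\rho|\lesssim r:=\sum_l r_l$, and $\eta:=\int_0^1r\to0$ as $n_0\to\infty$. Moreover*
$$\int_0^1\sup_{\operatorname{supp}\varphi_\zeta}|\rho|\,dt\le n^{-11}\qquad(\zeta\in\mathcal S_n).\tag{4.4}$$

**Proof.** By Lemma 3.1, a pair of types $j\le l$ contributes at most $\Pi_l\theta_l^{-3/5}\lambda_j(t)\lambda_l(t)$. For crossed tiles this uses the cutoff, or the factor $\theta_l^{1/2}$ carried by $U$. In addition there is a term $C\theta_l^{-1}\lambda_l^21_{\{t>t_l^*\}}$. Now apply (2.4).

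For (4.4), the pairs with larger type $l\ge n^{1/3}$ contribute $O(\theta_{\lceil n^{1/3}\rceil}^{1/4})$. The pieces of type less than $n^{1/3}$ have total $L^\infty_4$ norm $\exp(O(n^{2/3}))$. By (6.1), they contribute at most $\exp(O(n^{2/3}))/D_n$. $\square$

**Lemma 4.3.** *Let $u\in\mathcal S_{n+1}$, $n\ge n_0$ and $t\le t_n^*$. Then*
$$|f-F_u|\le a_n^{1/10}\Lambda_{n+1}m_{n+1}(t)\quad\text{on }\{|v-u|\le1\},$$
*and $|f|$ satisfies the same bound on $\{|v-iu/5|\le1\}$.*

**Proof.** Note that $\Lambda_{n+1}m_{n+1}\ge a_n^{2\gamma_{n+1}}$. By (e) and the choice of $\gamma_{n+1}$, the $J_l$ with $l\le n$ contribute at most $a_n^{4\gamma_{n+1}-5}$. The relevant $F_\zeta$ of generation $\le n$ are at distance $\gtrsim D_n$, so they are negligible by (4.2).

For $l\ge n+1$, (4.2) bounds the relevant pieces of type $l$ by $a_l^{1/4}\Lambda_lm_l(t)$.

If $l\le1.01n$, then $\Lambda_l\le a_n^{-0.07}\Lambda_{n+1}$, and we use Lemma 2.4(iii).

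If $l>1.01n$, then Lemma 2.4(ii) gives
$$\Lambda_lm_l(t)\le e\Lambda_le^{-A_l}\le a_l^{-o(1)}\Lambda_{n+1}e^{-A_{n+1}},$$
because $A_l-A_{n+1}\ge3q(l^2-(n+1)^2)$. Summing in $l$ gives the claim. $\square$

**Proposition 4.4.** *If $n_0$ is large, then $\tilde J_l(t)=\int_0^t(\rho J_l+\mathcal G_l)\,d\tau$ satisfies (c) and (d) with $X=1/16$.*

**Proof.** **Step 1.** We prove (c). The function $W_l$ is subadditive and decreases with $l$. So the three exponential factors in a term of $\mathcal G_l$ have product at most $e^{-W_l(v)}$.

We expand the pieces in atoms and apply Proposition 3.3. We keep the increasing factor $\lambda_l(t)$, and integrate $\lambda_{l_1}(t)\lambda_{l_2}(t)$ by (2.4).

If there is a block among the three atoms, the loss is $\theta_{l_2}^{-5/6}$. For crossed tiles this again uses the cutoff or the factor carried by $U$. For $t>t_{l_2}^*$ the loss may be $\theta_{l_2}^{-4/3}$, which the second estimate in (2.4) more than compensates. The two atoms of lower type bring a factor at most $\theta_{l_2}^{-1/10}$.

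Thus the terms whose atom of type $l$ is a block contribute to $X$ at most
$$\sum_{l_2\ge n_0}\Pi_{l_2}\theta_{l_2}^{1-5/6-1/10},$$
which is small. The terms whose atom of type $l$ is a tile, including those with three tiles, contribute at most $\Pi_l\theta_l^{1/20}$. The term $\rho J_l$ contributes $O(\eta)$.

**Step 2.** We prove (d). The measure $dv\,d\mu$ is invariant under the symmetries of the rectangle. So the integral of a term of $\mathcal G_l$ is at most the integral of its piece of type $l$ against $K$ or $N$ of the other two.

By Lemma 4.2 and (4.2), these terms give $O(\eta a_l^{9/10})$, apart from the contributions of $\chi_uK(|P_\zeta|,|P_{i\zeta}|)$ with $\zeta\in\mathcal S_n$, $n\le l$. By Lemma 3.2, each of those is
$$\lesssim A_{n+1}\sup_{t\le t_n^*}\int_{Z_u}|\text{piece of type }l|\,dv .$$
For $F$-pieces this is at most $a_l^{1-o(1)}$. For $J_l$ with $l\le1.01n$ it is $\lesssim A_{n+1}a_n^4a_l^{-13/5}\le a_l$. For $J_l$ with $l>1.01n$ it is at most $a_l$, by Lemma 2.4(ii). $\square$

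The following estimate is what allows the seeds to be small enough to be smooth. We state it for every $\delta$, since it will also give the local bounds.

**Proposition 4.5.** *Let $0<\delta\le1/100$, let $w_n$ be the corresponding weight, and put*
$$Y=a_n^5\sup_v\,w_n\sum_{l\le n}\sup_t|J_l| .$$
*If $n\ge n_0$ is large enough, depending only on $\delta$ and $q$, then*
$$a_n^5\int_0^1\sup_v\,w_n\sum_{l\le n}\big(|\rho J_l|+|\mathcal G_l|\big)\,dt\le C(\eta+n^{-1})(Y+1),$$
*with $C$ independent of $\delta$.*

**Proof.** Write $a=a_n$ and $w=w_n$. At sites of generation in $(2\delta n,n]$ we have $w\le2^\sigma\le a^{-\kappa}$. At sites of generation $\le2\delta n$ we have $w\le(H+1)^\sigma\le a^{-5+\delta/2}$, and the packets there have total height at most $a^{-16\delta^2}$. The same bounds on $w$ hold within planar distance $1$ of these sites.

By (2.2) and (4.2), the sum $\bar f$ of the moduli of all pieces of type $\le n$ therefore satisfies
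$$w\bar f\le(Y+1)a^{-5}.$$

Whenever we bound one factor of a term of $\mathcal G_l$ by a supremum, the other two give at most $r(t)$, by Lemma 4.2. The term $\rho J_l$ is immediate. We split the domain of integration of the remaining terms.

**Step 1.** Suppose a piece of type $j$ is evaluated where $|\xi|>n^3D_j$ or $|z|>n^3$. There it is at most $a^{-4}e^{-n^3}$, whereas $w\le n^\sigma$. This part is negligible, and we exclude it.

Suppose two of $v_1,v_2,v_3$ are within distance $\varrho/\sigma$. Then $v$ is equally close to the third. By (2.2), this part contributes $O(r(t)(Y+1)a^{-5})$.

**Step 2.** Now all three distances exceed $\varrho/\sigma$. Let $y_0$ be the vertex among $v_1,v_2,v_3$ at which $w$ is largest, so that
$$w(v)\bar f(y_0)\le3^\sigma(Y+1)a^{-5},\qquad 3^\sigma\le a^{-1.1\kappa}.$$
Let the other two pieces be $g(y)$ and $g'(y')$, of types $j\le j'$. By Step 1, $j'>\delta n$, so $a_{j'}\le a^{\delta^2}$. It is enough to show that the integral $I$ of $|g(y)g'(y')|$ over the present region is at most $a_{j'}^{0.0019}a^{-o(1)}$.

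We may bound $I$ by the $L^1$ norm of one piece times the largest integral of the other over a plane or a sphere. This is so because the gradient of $\alpha\cdot\beta$ has length at least $1$. Such a surface integral is at most $a^{-o(1)}$ for a combination of blocks as in (c), and at most $a_j^{-1}a^{-o(1)}$ for the tiles of generation $j$. We use (c), (d) and (4.1). Up to factors $a^{-o(1)}$:

- if $g$ is replaced by blocks, then $I\le a_{j'}^{9/10}$;
- if $g$ is a tile and $g'$ is replaced by blocks, then $I\le\min\{a_j,\ a_{j'}^{9/10}/a_j\}\le a_{j'}^{2/5}$;
- if both are tiles and $j\le0.999j'$, then $I\le a_{j'}/a_j\le a_{j'}^{0.0019}$.

Let both be tiles, at sites $\zeta\ne\zeta'$, with $j>0.999j'$. Where $|e_\zeta\cdot(y_0-y)|\ge a_j^{1/4}$, we integrate the delta function along $e_\zeta$, as in (3.2), and obtain $I\le a_{j'}a_j^{-1/4}a^{-o(1)}$. Where $|e_{\zeta'}\cdot(y_0-y')|\ge a_j^{1/4}$, we obtain $I\le a_j^{3/4}a^{-o(1)}$ in the same way.

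**Step 3.** In the remaining region, the planar part $\xi_0$ of $y_0$ satisfies
$$\xi_0=\zeta+x\,ie_\zeta+O(a_j^{1/4})=\zeta'+x'\,ie_{\zeta'}+O(a_j^{1/4}).$$
Here $|x'|\ge1$, and $|x|\gtrsim D_{j'}$ by Lemma 2.1(ii).

If the right angle of the triangle $y_0yy'$ is at $y_0$, then $|xx'\,e_\zeta\cdot e_{\zeta'}|\lesssim n^6$. By Lemma 2.1(iii), the tiles are crossed. Then $\xi_0$ and $\xi$ lie within distance $1$ of the vertices $\iota$ and $u\in\mathcal S_{j+1}$ of their rectangle.

If the right angle is at $y$ or $y'$, then one site is within $O(a_j^{1/5})$ of the axis through the other. By Lemma 2.1(iv), $\zeta'$ is $\omega\zeta$ or $-i\omega\zeta$. By Lemma 2.1(i), the two normal lines meet at the vertex $\iota$ of the corresponding rectangle. So $\xi$ is within distance $1$ of its fourth vertex, a site of generation $j$.

Thus $\xi$ is within distance $1$ of a site of generation $m\in\{j,j+1\}$. There are three cases.

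- If $m=n+1$, then $w(y_0)=\bar\nu_n^\sigma\ge w(v)$.
- If $2\delta n<m\le n$, then $w(v)=2^\sigma\le w(y_0)$.
- If $m\le2\delta n$, we bound the tile at $\zeta$ by its supremum, and use $w(v)a^{-16\delta^2}\le a^{-5}$.

In each case the contribution is $O(r(t)(Y+1)a^{-5})$. $\square$

## 5. Blow-up at Infinite Wave Number

In this section we solve (4.3). We require each $P_\zeta(0)$ to be a constant multiple of $\varphi_\zeta$, and we fix this constant by the final condition $E_\zeta(1)=0$.

Put $g_{n_0-1}=0$. For a family in the unit ball of $\mathcal X$ and $u\in\mathcal S_{n+1}$, $n+1\ge n_0$, define
$$\begin{aligned}
\tilde E_u(t)&=-\int_t^1\big(\mathcal A[f](\tau,u)-g_n(\tau)\big)\,d\tau,\\
\tilde O_u(t,v)&=\int_0^t\big(\mathcal A[f](\tau,v)-\mathcal A[f](\tau,u)\big)\,d\tau,\\
\tilde U_u(t)&=\int_0^t\exp\Big(\int_\tau^tk_u\Big)\big(\rho U_u+G(F_u,F_u,F_u)+\Sigma_u\big)(\tau)\,d\tau .
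\end{aligned}$$
Let $\tilde J_l$ be as in Proposition 4.4, and denote the resulting map by $\Phi$. A fixed point of $\Phi$ solves (4.3).

**Proposition 5.1.** *If $n_0$ is large, then $\Phi$ has a real fixed point of norm at most $1/4$.*

**Proof.** We first show that $\Phi$ maps the unit ball into the ball of radius $1/16$. Conditions (c), (d), (e) follow from Propositions 4.4 and 4.5. In Steps 1 and 2 we take $n\ge n_0$. For the first generation the same arguments apply with $k_u=\Sigma_u=0$.

**Step 1.** On $\operatorname{supp}\varphi_u$ we have $\mathcal A[f]=k_u+\rho$. By Lemma 3.2,
$$k_u(t,u)=g_n(t)\big(1+O(\varepsilon_n(t))\big)\qquad(t\le t_n^*).$$
Also $\int_{t_n^*}^1g_n\le\theta_n^2$. So (4.4) and Lemma 2.4(iv) give $|\tilde E_u|\lesssim n^{-1}\varepsilon_{n+1}$.

Write $e^{O_\zeta}=1+(e^{O_\zeta}-1)$, and likewise for $i\zeta$. Lemma 3.2(ii) controls the oscillation of the terms of $k_u$ which are of degree zero or one in these differences. The quadratic term is $O(n^{-20}g_n)$. Hence
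$$|\tilde O_u|\lesssim A_{n+1}(D_n^{-1}+n^{-20})+n^{-11}\lesssim n^{-11}.$$
This proves (a).

**Step 2.** By Lemma 3.2(i), $|k_u|\le g_n(1+C\varepsilon_n)$ everywhere. By Lemma 2.4(iv),
$$\Big|\exp\int_\tau^tk_u\Big|\le2\,\frac{m_{n+1}(t)}{m_{n+1}(\tau)}.$$
So it suffices to bound the sources by $\lambda_{n+1}(\tau)e^{-2|v-u|}T_u$ times a function of $\tau$ whose integral is small compared with $\theta_{n+1}^{1/2}$.

For $\rho U_u$ this function is $C\theta_{n+1}^{1/2}r$.

In $G(F_u,F_u,F_u)$, some vertex satisfies $|v_i-u|_u\ge|v-u|_u/3$. We bound that factor by its supremum. The first estimate in the proof of Lemma 3.1 holds for all dilations, and it controls the other two factors. This gives the function $\Pi_{n+1}\lambda_{n+1}(\tau)^2$, with integral at most $\Pi_{n+1}\theta_{n+1}$.

The term $\Sigma_u$ is supported in $Z_u$, where $T_u\gtrsim\theta_n^{400}/(b_{n+1}c_{n+1})$. In $\chi_uG(P_\zeta,P_{i\zeta},f)$, the vertex $v_3$ lies within distance $1$ of $iu/5$. Lemma 4.3 then gives the function $Ca_n^{1/10}\theta_n^{-400}g_n$, with integral at most $a_n^{1/20}$. This proves (b).

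**Step 3.** We obtain a contraction from Schwarz's lemma, following the idea of Earle and Hamilton [7]. Let $x\ne y$ have norm at most $1/4$. The families
$$x+\varsigma\,\frac{y-x}{2\|y-x\|},\qquad\varsigma\in\mathbb C,\ |\varsigma|\le1,$$
have common majorants satisfying (a)–(e) with $X=1$. All our estimates depend only on the majorants. So the images have common majorants satisfying (a)–(e) with $X=1/16$.

Their values at each point are holomorphic in $\varsigma$. Schwarz's lemma at $\varsigma=2\|y-x\|$ gives
$$\|\Phi(y)-\Phi(x)\|\le\tfrac14\|y-x\|.$$
Hence $\Phi$ has a unique fixed point in the ball of radius $1/4$. It is real because $\Phi$ commutes with complex conjugation. $\square$

We now finish the proof of the main result.

**Proof of Theorem 1.2.** Let $f$ be given by the fixed point. Since $O_\zeta$, $U_\zeta$ and $J_l$ vanish at $t=0$,
$$f_0=\sum_{n\ge n_0}\sum_{\zeta\in\mathcal S_n}\Lambda_nm_n(0)\,e^{E_\zeta(0)}\varphi_\zeta\ \ge0 .$$
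For $n>n_0$ the coefficients are at most $a_n^{\gamma_n-4}$. Each derivative costs a factor $O(c_n^{-1})$, and $|v|\lesssim D_n$ on the support of $\varphi_\zeta$. As $\gamma_n\to\infty$, $f_0$ is a Schwartz function.

Fix $T<1$. By Lemma 2.4(ii), $m_l\le e^{1-A_l}$ on $[0,T]$ for all large $l$. By (4.2), the series for $f$ converges in $L^\infty_4$, uniformly on $[0,T]$. So $f$ is the solution on $[0,1)$ with datum $f_0$.

(I) Take $\zeta_n=\omega^n$ and $t_n=t_{n-1}^*$. Then $m_n(t_n)\ge1/2$. By (a), (b) and Lemma 4.3,
$$f(t_n,v)\gtrsim\Lambda_n\qquad\text{for }|v-\zeta_n|_{\zeta_n}\le1/2 .$$
The $L^p$ norm over this box is $\gtrsim\Lambda_n(a_nb_nc_n)^{1/p}$. This increases with $p$, and for $p=4/3$ it equals $\lambda_n\theta_n^{-3/8}\to\infty$.

(II) Let $1<p<4/3$. By (b), (d) and (4.2),
$$\big\|\sup_t|F_\zeta|\big\|_{L^p_k}^p\lesssim a_n^{4-3p-o(1)},\qquad\big\|\sup_t|J_n|\big\|_{L^p_k}^p\lesssim a_n^{\frac9{10}-\frac{13}5(p-1)-o(1)}.$$
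Both exponents are positive, so the norms are summable in $n$. The case $p=1$ follows from Hölder's inequality.

Now fix a ball $B$, an exponent $1<p<\infty$, and $\delta\le1/100$ with $\delta p<1/2$. The sum of the functions $\sup_t|F_\zeta|$ is bounded on $B$, by (4.2).

The number $Y$ of Proposition 4.5 is finite, and $J_l=\tilde J_l$. Hence $Y\le C(\eta+n^{-1})(Y+1)$, so $Y\le1$ for all large $n$. By Lemma 2.3, $\sup_t|J_n|\le a_n^{-\delta}$ on $B$. Together with (d), this gives
$$\big\|\sup_t|J_n|\big\|_{L^p(B)}^p\le a_n^{9/10-\delta p}\le a_n^{2/5}.$$
These norms are again summable.

Each piece is continuous in $t$ up to $t=1$. The convergence of $f(t)$ therefore follows by dominated convergence. $\square$

## 6. Appendix

Here we recall the local theory in the form used above; see [11] for more general results.

For fixed $v_1$, the second factor in $K$ or $N$ is integrated over a plane, with weight $|v_1-v|^{-1}$. Plane integrals of $\langle\cdot\rangle^{-4}$ are uniformly bounded. Therefore
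$$|K(g,h)(v)|+|N(g,h)(v)|\le C\langle v\rangle^{-1}\|g\|_{L^\infty_4}\|h\|_{L^\infty_4}.\tag{6.1}$$

Since $|v|^2\le|v_1|^2+|v_2|^2$, one of the first two factors of $G$ supplies the weight $\langle v\rangle^{-k}$. So for $k\ge4$,
$$\|G(g,h,g')\|_{L^\infty_k}\le C_k\big(\|g\|_{L^\infty_k}\|h\|_{L^\infty_4}+\|g\|_{L^\infty_4}\|h\|_{L^\infty_k}\big)\|g'\|_{L^\infty_4}.$$
These estimates give local existence and uniqueness. By Gronwall's inequality they also give propagation of all weights.

The operators commute with translations. The same estimates, applied to difference quotients and with the Leibniz rule, propagate all derivatives.

Finally, write
$$f(t)=e^{\int_0^t\mathcal A[f]}f_0+\int_0^te^{\int_\tau^t\mathcal A[f]}G(f,f,f)\,d\tau .$$
If $f_0\ge0$, the negative part satisfies $\|f^-(t)\|_{L^\infty_4}\le C\int_0^t\|f^-\|_{L^\infty_4}\,d\tau$ on each compact interval. Hence $f\ge0$.
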